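\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{fact}{Fact}

\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\R{\mathbb R}\def\F{\mathbb F}
\def\A{\mathbb A}\def\PP{\mathbb P}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cH{\mathcal H}\def\cI{\mathcal I}
\def\cL{\mathcal L}\def\cO{\mathcal O}\def\cP{\mathcal P}\def\cY{\mathcal Y}
\def\ga{\mathfrak a}\def\gm{\mathfrak m}\def\go{\mathfrak o}
\def\gA{\mathfrak A}\def\gJ{\mathfrak J}\def\gM{\mathfrak M}
\def\gX{\mathfrak X}\def\gZ{\mathfrak Z}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Spf}{Spf}
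\DeclareMathOperator{\Proj}{Proj}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Mat}{Mat}

\title[Given monodromy and given fundamental group]{Abelian varieties with given monodromy over a base with given fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let a semisimple $\Q$-group $G$, compact at infinity, act by quasi-isogenies on an abelian variety $X/\F_p^{ac}$. Under a condition on slopes we deform $X$, up to isogeny, into a family whose monodromy group is exactly the image of $G$. Up to multiplicities, all connected monodromy groups in characteristic $p$ arise in this way. In higher rank the base can usually be chosen smooth and projective, with fundamental group the profinite completion of a given $p$-arithmetic lattice. For example, for every $p$ there is a family of abelian sevenfolds over a smooth projective surface $S$ whose monodromy maps $\pi_1(S)$ isomorphically onto an open subgroup of $\prod_{\ell\ne p}G_2(\Z_\ell)$.
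\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The monodromy of a family of complex abelian varieties is controlled by Hodge theory. Its neutral component is normal in the Hodge group of a very general fibre, so only classical groups and minuscule weights can occur. In characteristic $p$ there is much more room. Fix any prime $p$ and put $k=\F_p^{ac}$. Let $Y$ be an abelian scheme over a normal connected $k$-variety $S$, and let $\xi\in S(k)$. The \'etale fundamental group $\pi_1(S,\xi)$ acts on $T^pY_\xi=\prod_{\ell\neq p}T_\ell Y_\xi$ and on $V^pY_\xi=\Q\otimes T^pY_\xi$. The $\ell$-adic monodromy group $G_{\xi,\ell}$ is the Zariski closure of its image in $\GL(V_\ell Y_\xi)$.

Pink asked for criteria which decide whether a group with a faithful representation has this form. B\"ultel \cite[Theorem 1.2]{B1} proved that every representation of a semisimple group is contained in the monodromy of a family over some projective curve. His theorem requires an odd $p$ and a CM field of large degree, and it gives no control over the base. The purpose of this work is to replace his hypotheses by a sharp one, and to prescribe not only the Zariski closure of the monodromy, but its image and even the group $\pi_1(S,\xi)$ itself.

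We need some notation. Put $W=W(k)$ and $K=W[\frac1p]$, with Frobenius $\sigma$. Let $G$ be a simply connected semisimple $\Q$-group such that $G(\R)$ is compact, with $\Q$-simple factors $G_1,\dots,G_c$. Let $X/k$ be an abelian variety, and let $\rho$ be a homomorphism with finite kernel from $G$ to the algebraic group of units of $\End^0(X)$. Then $G(K)$ acts on the covariant rational Dieudonn\'e module $(N(X),\phi)$, and $\phi\circ b=\sigma(b)\circ\phi$.

\begin{defn}\label{deformable}
We call $(G,X)$ deformable if there is some $b\in G(K)$ with the following properties:
\begin{itemize}
\item[(N.1)] All slopes of the isocrystal $(N(X),\phi b)$ lie in $[0,1]$.
\item[(N.2)] The Newton cocharacter of $b$ is non-trivial in every $G_i$.
\end{itemize}
A support is a product $H=H_1\times\dots\times H_c$, where $H_i$ is a $\Q_p$-simple factor of $G_{i,\Q_p}$ in which this cocharacter is non-trivial.
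\end{defn}

Write $G_{i,\Q_p}=H_i\times H_i'$, and let $r_i$ be the $\Q_p$-rank of $H_i$. Compact open subgroups $U_i\subset H_i'(\Q_p)\times G_i(\A^{p,\infty})$ give cocompact lattices $\Gamma_i=G_i(\Q)\cap H_i(\Q_p)U_i$ in $H_i(\Q_p)$. If the $U_i$ are small enough, then $\prod_i\Gamma_i$ is torsion free, preserves $T^pX$, and acts trivially on it modulo some integer $n_0\geq3$ prime to $p$. By a \emph{small lattice} we mean any subgroup of finite index in such a product. Our main result is:

\begin{thm}\label{main}
Let $(G,X)$ be deformable with support $H$.
\begin{itemize}
\item[(i)] There are an abelian scheme $Y$ over a smooth connected $k$-variety $S$, a point $\xi\in S(k)$ and an isogeny $Y_\xi\to X$ which identifies $G_{\xi,\ell}$ with $\rho(G)_{\Q_\ell}$ for all $\ell\neq p$.
\item[(ii)] Suppose that all $r_i\geq1$, and let $\Gamma$ be a small lattice. Then $S$ can be chosen projective of dimension $\sum_ir_i$, and such that the image of $\pi_1(S,\xi)$ in $\GL(V^pX)$ is the closure of $\rho(\Gamma)$.
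\item[(iii)] Suppose moreover that all $r_i\geq2$, and that no $\sigma$-orbit in the affine Dynkin diagram of $H_K$ contains two adjacent nodes. Then one can achieve in addition that
$$\pi_1(S,\xi)\cong\widehat\Gamma,$$
the profinite completion of $\Gamma$, with monodromy induced by $\rho$.
\end{itemize}
\end{thm}

Definition \ref{deformable} loses nothing, in the following sense:

\begin{thm}\label{converse}
Let $Y$ be any abelian scheme over a normal connected $k$-variety, and let $\ell\ne p$. Then there are a deformable pair $(G,X)$ and an isomorphism $G_{\xi,\ell}^\circ\cong\rho(G)$ over $\Q_\ell^{ac}$ under which $V_\ell Y_\xi$ and $V_\ell X$ have the same irreducible constituents.
\end{thm}

\subsubsection*{Comments and Examples:}
In the situation of (ii), a general curve section of $S$ through $\xi$ has the same monodromy image. Moreover, $G$-invariant endomorphisms and polarizations of $X$ have multiples which extend to $Y$, by fact \ref{tate} below.

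Let us recover \cite[Theorem 1.2]{B1}, using the notation of that paper. Let $G$ be the simply connected cover of $\Res_{L^+/\Q}G^+$, and put $X=B\otimes_L\overline X$. Here $\overline X$ has complex multiplication by $L$, with slopes $a/r$ and $1-a/r$, where $2a\leq r$. By condition (X.2) of loc.\ cit., the Jacobson--Morozov cocharacter $\mu$ of the unipotent element $u$ has weights in $[-a,a]$ on $B$. The element $b=(\mu(p),1,\dots,1)$ therefore moves the slopes by at most $a/r$. So part (ii) applies. The bound (X.1), the auxiliary representation $B'$ and the assumption $p\neq2$ are not needed.

The hypothesis of (iii) holds if every $H_i$ is the Weil restriction of a split group of rank at least two, or of any exceptional group. It does not restrict the representation. Indeed, let $G_0/\Q$ be compact at infinity and split at $p$, and let $B$ be a faithful rational representation. Let $\mathcal E$ be a supersingular elliptic curve, and let $F$ be a totally real field of degree $r$ in which $p$ is inert. Then $(\Res_{F/\Q}G_{0,F},B\otimes F\otimes\mathcal E)$ is deformable for large $r$, because an element $(\mu(p),1,\dots,1)$ produces slopes $\frac12+O(\frac1r)$.

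For $G_2$, $F_4$ and $E_8$ no auxiliary field is needed, and the congruence subgroup property is known. We obtain families of dimension $7$, $26$ and $248$ whose monodromy representation is \emph{injective}, see corollary \ref{exceptional}. The $G_2$-example uses both end points of the interval in (N.1).

The two theorems together answer Pink's question for connected groups, up to multiplicities. We do not determine the possible component groups, nor the possible multiplicities in theorem \ref{converse}.

\subsubsection*{The tools of the proof:}
We first replace $b$ by a twisted Coxeter element $w$ of the affine Weyl group of $H$. Suppose for simplicity that $c=1$. Inside a Rapoport--Zink space we construct a smooth formal scheme $\gZ$ of dimension $r_1+1$, whose generic points have Frobenius $\phi\dot w$. Its reduced scheme is a normal crossings divisor made of Deligne--Lusztig varieties, and the dual complex is the building of $H(\Q_p)$.

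The main point is that a Hasse invariant vanishes exactly on this divisor. So $\Gamma\backslash\gZ$ is the neighbourhood of a projective divisor with ample normal bundle, and this forces it to be algebraic. We take for $S$ a smooth member of the linear system of a multiple of the divisor. The Lefschetz theorem then reads off $\pi_1(S)$ from the building. At no stage do we have to cut out a group by endomorphisms of exterior powers, which is the source of the numerical hypotheses in \cite{B1}.

\subsubsection*{Related results:}
Katz found $G_2$-monodromy over the affine line by means of exponential sums \cite[Chapter 9]{Ka}. For odd $p$, B\"ultel \cite{B3} studies sixfolds with monodromy $\mathrm{SO}(3)^2$, and $56$-folds whose monodromy is a product of copies of $G_2$. Pink \cite{Pi} proved that ordinary abelian varieties obey the classical constraints.

The idea of deforming a basic point is B\"ultel's, who credits Oort and van der Put. He also developed displays with non-minuscule structure in \cite{B2}. Our charts are modelled on the deformations of Faltings \cite{Fa}, and their gluing resembles Kim's construction of Rapoport--Zink spaces of Hodge type \cite{Kim}. The description of the special fibre is that of G\"ortz and He \cite{GH}. The algebraization is a variant of an argument of Hartshorne \cite{Ha}. Theorem \ref{converse} rests on the independence results of Chin, Drinfeld and D'Addezio \cite{Ch,Dr,DA}.

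\section{Coxeter Lattices}

In this chapter we produce the Dieudonn\'e modules which will be deformed. Here and in the next chapter, $H=H_1\times\dots\times H_c$ is a product of simply connected $\Q_p$-simple groups.

\subsection{Coxeter elements}
Choose a maximal $K$-split torus $A\subset H$, defined over $\Q_p$, whose apartment $\gA$ contains a $\sigma$-stable alcove $\ga$. Its centralizer $T$ is a maximal torus. Let $\cI$ be the Iwahori group scheme of $\ga$, and put $I=\cI(W)$. Let $W_a$ be the affine Weyl group; a dot denotes a lift to $H(K)$. Every simple reflection $s$ has a parahoric group scheme $\cP_s$ over $W$.

The simple reflections of $H_i$ fall into $d_i=r_i+1$ orbits under $\sigma$. A \emph{Coxeter element} is a product $w=s_1\cdots s_d$ with one factor from each orbit, so that $d=\sum_id_i$. We write $w_i$ for its component in $H_i$.

For $u\in W_a$, some power $(\sigma u)^n$ is a translation of $\gA$ by a vector $n\nu_u$. Up to sign and conjugation, $\nu_u$ is the Newton cocharacter of $\dot u$. The \emph{axis} of $u$ is $\{z\in\gA\mid\sigma u(z)=z+\nu_u\}$. One calls $u$ \emph{straight} if exactly $n\ell(u)$ walls separate $\ga$ from $(\sigma u)^n\ga$, for all $n\ge1$. This clearly holds if the axis meets $\ga$. If the $H_i$-component of $u$ misses a $\sigma$-orbit, then its double coset lies in a $\sigma$-stable parahoric subgroup. By Lang's theorem it then consists of elements which are $\sigma$-conjugate to $1$.

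\begin{fact}\label{straight}
Every $\sigma$-conjugacy class of $H(K)$ contains a lift of a straight element. If $u$ is straight, then $IuI$ is a single orbit under $\sigma$-conjugation by $I$, over any algebraically closed extension of $k$. See \cite[Theorem 3.7, Proposition 4.5]{He1}, and \cite{He2} for $p$-adic groups.
\end{fact}

\begin{fact}\label{coxeter}
Coxeter elements are straight, and the axis of a straight element is contained in no wall \cite[Propositions 3.1 and 3.2]{HN}. In particular $\nu_{w_i}\neq0$.
\end{fact}

\begin{lem}\label{choicew}
If $(G,X)$ is deformable with support $H$, then there is a Coxeter element $w$ of $H$ whose axis meets $\ga$, and such that the slopes of $(N(X),\phi\dot w)$ lie in $[0,1]$.
\end{lem}
\begin{proof}
Represent $b$ by a straight element $u$ for the group $G_{\Q_p}$. By (N.2), a reduced word for $u$ meets every $\sigma$-orbit of every $H_i$. So it has a subword $w$ which is a Coxeter element of $H$. As $\dot w$ lies in the closure of $IuI$, the slope condition passes to $w$ by Grothendieck's specialization theorem.

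By fact \ref{coxeter} we can conjugate $\sigma w$ under $W_a$ until the axis meets $\ga$. The new element is straight, so its $H_i$-component still has length $d_i$. That component has non-zero Newton cocharacter, and hence meets all $d_i$ orbits. So the new element is again a Coxeter element.
\end{proof}

\subsection{Root curves}
For a simple reflection $s$, consider the affine root group which fixes the half apartment bounded by the wall of $s$ and not containing $\ga$. We choose a curve $y_s:\A^1_W\to\cP_s$ in this group with $y_s(0)=1$. We require that $t\mapsto Iy_s([t])$ identifies $\A^1$ with the complement of $I\dot s$ in the perfect projective line $I\backslash\cP_s(W)$.

In the coordinates of \cite[4.1--4.3]{BT} we take
$$y_s(t)=x_a(\gamma t),\qquad y_s(t)=x_a(0,\gamma t)\qquad\text{or}\qquad y_s(t)=x_a(\gamma t,\vartheta\gamma\bar\gamma t^2)$$
for a suitable constant $\gamma$. The last two cases occur only for odd unitary groups. There $\vartheta$ is an element of the relevant quadratic extension, of maximal valuation subject to $\vartheta+\bar\vartheta=1$. Put $Y_s=y_s'(0)\in\Lie H_K$. This is an eigenvector of $A$.

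\subsection{Existence of lattices}
Fix a Coxeter element $w=s_1\cdots s_d$. Let $(N,\phi)$ be an isocrystal with slopes strictly between $0$ and $1$, together with a homomorphism from $H$ to its $\Q_p$-group of automorphisms.

\begin{defn}
Let $M\subset N$ be a direct sum of lattices in the isoclinic parts, and put $M'=\phi^{-1}M$. We call $M$ a Coxeter lattice if:
\begin{itemize}
\item[(L.1)] The stabilizer of $M$ in $H(K)$ is $I$.
\item[(L.2)] $pM'\subset\dot wM\subset M'$.
\item[(L.3)] For all $n_j\in\{1,\dot s_j\}$ and all non-zero $(c_j)\in k^d$, the element $\sum_j[c_j]\Ad(n_1\cdots n_{j-1})Y_{s_j}$ does not preserve $M'$.
\end{itemize}
\end{defn}

\begin{prop}\label{lattice}
Suppose that $H$ acts with finite kernel, that the axis of $w$ meets $\ga$, and that the slopes of $\phi\dot w$ lie in $[0,1]$. Let $U'$ be a compact group of automorphisms of $(N,\phi)$ commuting with $H$. Then some $N^m$ contains a $U'$-stable Coxeter lattice $M=M_0\oplus M_1$, with $M_0\subset N$ and $M_1\subset N^{m-1}$, such that $(M,\phi\dot w)$ is minimal in the sense of \cite{Oo}.
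\end{prop}
\begin{proof}
We normalize valuations by $v(p)=1$. Let $L/\Q_p$ be a finite Galois extension which splits $T$, and write $K\otimes L=\prod_jK_j$. A Chevalley basis of $H_L$ identifies the apartment of $T_{K_j}$ with $X_*(T_L)_\R$. Let $z_j$ be the image of $z\in\gA$ in it. Decompose
$$N\otimes_{\Q_p}L=\bigoplus_{\mu,e}B_\mu\otimes_LN_{\mu,e},$$
where $B_\mu$ is the irreducible $H_L$-module of highest weight $\mu$, and $N_{\mu,e}$ is isoclinic of slope $e$.

Choose $n$ with $ne\in\Z$, and a $W\otimes\cO_L$-lattice in $N_{\mu,e}$ which is preserved by $U'$ and by $p^{-ne}\phi^n$. If $v'$ is its valuation, then $v(u)=\min_{0\leq i<n}(v'(\phi^iu)-ie)$ is $U'$-invariant and satisfies $v(\phi u)=v(u)+e$. On $B_\mu\otimes_LK_j$ we take the valuation of the Weyl lattice, and we add $\chi(z_j)$ to it on the weight space $\chi$. Tensor products and direct sums now yield a valuation $v_z$ on $N\otimes L$. It is $I$-invariant if $z\in\ga$. For $g$ in the normalizer of $A$ in $H(K)$, and $u$ of slope $e$, it satisfies
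\begin{equation}\label{equiv}
v_{gz}(gu)=v_z(u),\qquad v_{\sigma z}(\phi u)=v_z(u)+e.
\end{equation}

For $Y\in\Lie H_K$ put $v_z(Y)=\inf_u(v_z(Yu)-v_z(u))$. We claim:
\begin{equation}\label{wall}
z\mapsto v_z(Y_s)\text{ is affine, zero on the wall of $s$, and negative on }\ga.
\end{equation}
The function is affine, with linear part the $A$-weight of $Y_s$. So only its value on the wall is in question.

A Chevalley generator $X_\alpha$ is not divisible by $p$ on a Weyl lattice on which its simple factor acts non-trivially. To see this, we may assume that $-\alpha$ is simple. Join the support of $\mu$ to $-\alpha$ by a shortest path $\alpha_1,\dots,\alpha_n=-\alpha$ in the Dynkin diagram. Then $X_{-\alpha_n}\cdots X_{-\alpha_1}$ sends the highest vector to a generator of a weight space of the lattice.

It follows that $v_z(\sum\gamma_\alpha X_\alpha)=\min(v(\gamma_\alpha)+\alpha(z_j))$ on the $j$th component. By the definition of the Bruhat--Tits valuation, this proves \eqref{wall} for the first two kinds of root curves. For the third kind the value on the wall is $-v(\vartheta)/2$, which is zero if $p\neq2$.

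If $p=2$ we correct the construction on each factor $\SL_{2n+1}$ of $H_L$ that comes from an odd unitary group over $K$. Write its roots as $\epsilon_a-\epsilon_{a'}$ with $|a|,|a'|\leq n$. Replace $z_j$ by $z_j+\zeta$, where $(\epsilon_0-\epsilon_a)(\zeta)=v(\vartheta)/2$ for all $a\neq0$. The relative Weyl group fixes $\zeta$, so \eqref{equiv} persists. Every element $x_a(u,u')$ satisfies $v(u')\leq2v(u)+v(\vartheta)$, so $I$-invariance persists too. Since $v(\vartheta)\le0$, the value on the wall becomes $\min(0,-v(\vartheta))=0$. Thus \eqref{wall} holds in all cases.

Now let $x\in\ga$ lie on the axis. Let $M_1$ be the direct sum of the finitely many distinct lattices $\{v_x\geq r\}$ with $0\le r<1$, and put $M_0=N\cap\{v_x\geq0\}$. By \eqref{equiv}, the operator $\phi\dot w$ raises $v_x$ by exactly $e-\chi(\nu_w)$ on the part of slope $e$ and $A$-weight $\chi$. It preserves the grading by these numbers, which therefore are its slopes. They lie in $[0,1]$, whence (L.2). Each isoclinic part of $(M,\phi\dot w)$ is stable under all operators $p^i(\phi\dot w)^{i'}$ of non-negative slope. This says that it is minimal.

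An element $Y\in\Lie H_K$ preserves $M$ if and only if $v_x(Y)\geq0$. It preserves $M'$ if and only if $v_{x'}(Y)\geq0$, where $x'=\sigma^{-1}x\in\ga$. A subgroup strictly larger than $I$ contains some $y_s(W)$. If it preserved $M$, so would $Y_s$, contrary to \eqref{wall}. This gives (L.1).

Finally consider (L.3). The $j$th summand belongs to the wall of the reflection $n_1\cdots n_{j-1}s_j(n_1\cdots n_{j-1})^{-1}$. As the $s_j$ are distinct, these walls are distinct, and every non-zero summand has negative valuation at $x'$. Summands of different $A$-weights cannot cancel. Those of equal weight have different valuations, since their walls differ. So the sum has negative valuation.
\end{proof}

\section{The Formal Scheme}

In this chapter $M\subset N$ is a Coxeter lattice. We attach to it a smooth formal scheme with an action of $H(\Q_p)$.

Let $\gM$ be the product, over the isoclinic parts of $N$, of the Rapoport--Zink spaces of $p$-divisible groups over $k$-schemes with a quasi-isogeny to the given one \cite[Theorem 2.16]{RZ}. We pass freely between formal $p$-divisible groups and nilpotent displays \cite{Zi}. By \cite{Lau}, arbitrary $p$-divisible groups have displays too, compatibly with base change and duality. Over perfect rings these are the Dieudonn\'e modules.

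Let $\go$ be the valuation ring of the completed algebraic closure of a Laurent series field over $k$, with maximal ideal $\gm$. The $\go$-valued points are Zariski dense in every complete noetherian local $k$-algebra with residue field $k$.

\begin{fact}\label{rigid}
Over $\go/\varpi$, with $0\ne\varpi\in\gm$, every quasi-endomorphism of a constant isoclinic $p$-divisible group is constant \cite[Section 4.1]{CS}. Hence a point $\Spf\go\to\gM$ is determined by its $p$-divisible groups together with the quasi-isogenies of their special fibres.
\end{fact}

\subsection{The special fibre}\label{special}
For a perfect $k$-algebra $R$ put
$$\cB(R)=\cP_{s_1}(W(R))\cdots\cP_{s_d}(W(R)).$$
The set $\cB(k)$ is the closure of $IwI$, so (L.2) holds for all its elements.

In the Witt vector affine flag variety \cite{Zh}, consider the closed subscheme of all $hI$ with $h^{-1}\sigma(h)\in\cB(k)$. It is a product over $i$. No element of $Iw_iI$ is $\sigma$-conjugate to $1$, so only proper subwords $u$ of $w_i$ contribute to the $i$th factor. Let $\cP$ be the smallest $\sigma$-stable standard parahoric containing such a $u$. By Lang's theorem, the closure of $IuI$ contributes
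$$\coprod_{g\in H_i(\Q_p)/\cP(\Z_p)}g\,\overline X(u).$$
Here $\overline X(u)$ is the perfection of the closed Deligne--Lusztig variety of $u$, which is a Coxeter element for the reductive quotient of $\cP$; compare \cite{GH}. It is irreducible \cite{Lu}. So the components of the $i$th factor correspond to the vertices of the building of $H_i(\Q_p)$, and their non-empty intersections correspond to the simplices.

The rule $hI\mapsto\sigma(h)M$ maps this scheme to $\gM$, injectively by (L.1). The components are proper. A quasi-compact subset of $\gM$ meets only finitely many of their images, since it consists of lattices at bounded distance from $M$. So the map is a universal homeomorphism onto a reduced closed subscheme $D\subset\gM$.

\subsection{Charts}
Let $y\in D(k)$. We can represent it by $h\in H(K)$ such that
$$b_0:=h^{-1}\sigma(h)=n_1\cdots n_d\,g_0,\qquad n_j\in\{1,\dot s_j\},\quad g_0\in I.$$
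Define
\begin{equation}\label{chart}
b(t)=y_{s_1}(t_1)n_1\cdots y_{s_d}(t_d)n_d\,g_0\in H(K[t_1,\dots,t_d]).
\end{equation}
Its values on $W^d$ lie in $\cB(k)$. Hence $Q=b(t)^{-1}pM'[t]$ lies between $pM[t]$ and $M[t]$. The quotient $M[t]/Q$ is killed by $p$ and has projective dimension at most one, so it is projective over $k[t]$.

Put $\sigma(t_j)=t_j^p$. Base change of $(M[t],Q,\phi b(t),\frac1p\phi b(t))$ along $t_j\mapsto[t_j]$ gives a display over $\A^d_k$. Its Hodge filtration $Q/pM[t]$ is the kernel of $b(t)$ modulo $p$. It defines a morphism $q$ from $\A^d_k$ to a Grassmannian.

Let $\tau_i$ be the product of those $t_j$ for which $s_j$ belongs to $H_i$ and $n_j=1$. There is at least one such $j$. Let $J$ be the radical ideal $(\tau_1,\dots,\tau_c)$.

\begin{lem}\label{charts}
\begin{itemize}
\item[(i)] The Newton polygon of the display is that of $N$ exactly on $V(J)$. It is that of $(N,\phi\dot w)$ exactly where $\tau_1\cdots\tau_c\neq0$. There the geometric fibres are isomorphic to $(M,\phi\dot w)$.
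\item[(ii)] The morphism $q$ is unramified at $0$. The display and the quasi-isogeny $\sigma(h)$ identify $\Spf k[[t]]$ with a closed formal subscheme $Z_y$ of the completion of $\gM$ at $y$.
\end{itemize}
\end{lem}
\begin{proof}
The $H_i$-component of $b([t])$ lies in $Iw_iI$ if $\tau_i(t)\ne0$. Otherwise it is $\sigma$-conjugate to $1$. The weights of $H$ on each isoclinic part of $N$ are invariant under the Weyl group. So the sum of the squares of the slopes exceeds that of $N$ by $\sum_{\tau_i(t)\neq0}\operatorname{tr}(\nu_{w_i}^2|N)$. Together with fact \ref{straight} this gives (i).

The derivative of $b(t)b_0^{-1}$ at $0$ in the direction $([c_j])$ is the element in (L.3). If $dq$ vanished in this direction, that element would preserve $M'$. So $dq$ is injective. Modulo $(t)^2$ we have $\sigma([t_j])=0$. Therefore the display is the deformation of its fibre at $0$ which belongs to the lift $q$ of the Hodge filtration \cite[Theorem 48]{Zi}. So the tangent map of $\Spf k[[t]]\to\gM$ is $dq$.
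\end{proof}

\subsection{Versality}
We call a point $\Spf\go\to\gM$ \emph{admissible} if its Dieudonn\'e module, with its decomposition according to the factors of $\gM$, can be written as $(M\otimes W(\go),\phi b)$ with $b\in\cB(\go)$, in such a way that the quasi-isogeny of the special fibre is given by an element of $H(K)$. This notion involves no choices, and it is invariant under $H(\Q_p)$.

\begin{prop}\label{versal}
The admissible points centred at $y$ are exactly the $\go$-valued points of $Z_y$. In particular $Z_y$ depends only on $y$.
\end{prop}
\begin{proof}
Points of $Z_y$ are admissible. For the converse we may assume, by (L.1), that the quasi-isogeny is $\sigma(h)$, so that $b$ specializes to $b_0$. Working through the factors from right to left, we can write any such element of $\cB(\go)$ as
\begin{equation}\label{decomp}
b=a\cdot b([t]),\qquad t\in\gm^d,\quad a\in\cI(W(\go))\text{ specializing to }1.
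\end{equation}
We view these elements as matrices of maps $M\to M'$. Then $b$ and $pb^{-1}$ are integral, and the kernel of $b$ modulo $p$ is $q(t)$. Since $q$ is unramified at $0$, we have:
\begin{equation}\label{lip}
\text{if $b\equiv b'$ modulo $(p,[\varpi])$, then $t\equiv t'$ modulo $\varpi$.}
\end{equation}

\emph{First step: we may assume $b\equiv b_0$ modulo $[\varpi]$, for some non-zero $\varpi\in\gm$.} Fix a large $n$. Choose $\varpi$ such that it divides $t$ and $a\equiv1$ modulo $(p^n,[\varpi])$. As $\cI$ is smooth, $a$ is congruent modulo $[\varpi]$ to some $a_1$ which specializes to $1$ and is trivial modulo $p^n$. Then $ha_1h^{-1}$ lies in a deep congruence subgroup of $\cI(W(\go))$. By Lang's theorem it equals $g\sigma(g)^{-1}$, with $g$ in the same subgroup and specializing to $1$. The element $g'=h^{-1}gh$ lies in $\cI(W(\go))$, and $g'^{-1}a_1b_0\sigma(g')=b_0$. So $g'^{-1}b\sigma(g')$ has the required property. Here and below we use that $W(\go)/[\varpi]$ has no $p$-torsion.

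\emph{Second step: iteration.} For $0\le\delta\in\Z[\frac1p]$ consider the ideal $\gJ_\delta=[\varpi]\cdot W(\varpi^\delta\go)$. Note that $\sigma(\gJ_\delta)\subset\gJ_{p\delta+p-1}$, and that $pz\in\gJ_{p\delta}$ implies $z\in\gJ_\delta$.

Let $g\in\cI(W(\go))$ have a matrix on $M'$ which is congruent to $1$ modulo $\gJ_0$. Using \eqref{decomp}, write
$$b\,\sigma(g)=\Psi(g)\,b([t(g)]).$$
By \eqref{lip} we have $t(g)\in\varpi\go^d$. So $\Psi(g)\equiv1$ modulo $\gJ_0$ as well.

Suppose that two such elements satisfy $g\equiv g'$ modulo $\gJ_\delta$, and put $t=t(g)$, $t'=t(g')$. By \eqref{lip} we have $t\equiv t'$ modulo $\varpi^{p\delta+p}$. Hence the coordinates of $[t]-[t']$ lie in $\gJ_{p\delta+p-1}$. Now
$$\Psi(g)-\Psi(g')=\Bigl(b\,(\sigma(g)-\sigma(g'))+\Psi(g')\bigl(b([t'])-b([t])\bigr)\Bigr)\,b([t])^{-1}.$$
The large bracket has entries in $\gJ_{p\delta+p-1}$, and $pb([t])^{-1}$ is integral. Therefore $\Psi(g)\equiv\Psi(g')$ modulo $\gJ_{\delta+1-1/p}$.

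It follows that the matrices $\Psi^n(1)$ converge to a matrix $g$ which specializes to $1$, and that $b\sigma(g)=g\,b([t])$ for some $t\in\gm^d$. Then $\sigma(g)$ is an isomorphism from $(M\otimes W(\go),\phi b([t]))$ to $(M\otimes W(\go),\phi b)$. We conclude by fact \ref{rigid}.
\end{proof}

\subsection{Gluing}

\begin{prop}\label{glue}
There is a locally noetherian formal subscheme $\gZ\subset\gM$, stable under $H(\Q_p)$, with reduced scheme $D$ and with completion $Z_y$ at each $y\in D(k)$. It is equivariantly isomorphic to $\prod_i\gZ_i$, where $\gZ_i$ is the formal scheme attached to $(H_i,w_i,M)$.
\end{prop}
\begin{proof}
Fix $y$. We first solve $\tilde h^{-1}\sigma(\tilde h)=b([t])$ near the origin of $V(J)$. This scheme is a union of coordinate subspaces. On each of them, and on each intersection, $b([t])$ takes values in a $\sigma$-stable standard parahoric $\cP$. The Lang map of its Greenberg transform yields a pro-\'etale $\cP(\Z_p)$-torsor of solutions. We give these torsors a common base point over the origin.

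Their quotients by $\cI(\Z_p)$ are finite \'etale. Over a small \'etale neighbourhood $U$ of $0$ in $V(J)$, the quotients therefore have sections through the base point which agree on the intersections. The sections define $\cI(\Z_p)$-torsors, and these glue to a torsor $\tilde U\to U$ with a solution $\tilde h\in H(W(\cO(\tilde U))[\frac1p])$. After translation by an element of $H(\Q_p)$, its value at the base point is $h$.

Let $\tilde U^{(n)}$ be the lift of $\tilde U$ to a pro-\'etale scheme over $V(J^n)$. The display is nilpotent over it, and the quasi-isogeny $\sigma(\tilde h)$ lifts uniquely. We get morphisms $\tilde U^{(n)}\to\gM$. Each of them factors through a finite level $U_y^{(n)}$, which is \'etale over $V(J^n)$. By lemma \ref{charts} the morphism for $n=2$ is unramified at the base point. After shrinking, it is unramified everywhere.

Consider a $k$-point of $\tilde U$ with image $y'$. The completion of $\A^d$ at this point embeds into $\gM$, and its $\go$-valued points are admissible. By proposition \ref{versal} it lies in $Z_{y'}$, and it equals $Z_{y'}$ for reasons of dimension. By lemma \ref{charts}(i) the two ideals $J$ correspond.

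So the image of any completed local ring of $U^{(n)}=\coprod_yU_y^{(n)}$ depends only on the image point in $\gM$. Consequently $U^{(n)}\times_\gM U^{(n)}$ is an \'etale equivalence relation. Its quotient is an algebraic space $\gZ^{(n)}$ with a monomorphism to $\gM$.

The reduced space $\gZ^{(1)}$ maps bijectively to $D$. An $\go$-valued point of $D$ lifts to an element of $H(W(\go)[\frac1p])$, so it is admissible, and its Newton polygon is constant. Hence the completion of $D$ at $y$ lies in $V(J)\subset Z_y$. Thus $\gZ^{(1)}\to D$ is \'etale, and so it is an isomorphism. The $\gZ^{(n)}$ are nilpotent thickenings of $D$, hence closed subschemes of $\gM$. Their union $\gZ$ has the stated completions. It is stable under $H(\Q_p)$ by proposition \ref{versal}.

Finally, $M$ is a Coxeter lattice for each $(H_i,w_i)$. Let $H$ act on $N\oplus N^c$, as before on $N$, and through $H_i$ on the $i$th further copy. The formal scheme of $M\oplus M^c$ lies in $\gM\times\gM^c$. Its projections to $\gZ$ and to $\prod_i\gZ_i$ are bijective, and they are the identity in the charts \eqref{chart}. So both are isomorphisms.
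\end{proof}

The reduced scheme $D_i$ of $\gZ_i$ is a connected normal crossings divisor. A torsion free cocompact lattice $\Gamma_i\subset H_i(\Q_p)$ acts freely on the vertices of the building and preserves their types. So the quotient $\Gamma_i\backslash\gZ_i$ is a formal scheme, locally isomorphic to $\gZ_i$, and $\Gamma_i\backslash D_i$ is proper.

\section{Algebraization and Fundamental Groups}

In this chapter we provide the two global tools. Both depend on Grothendieck's Lefschetz theory and on purity \cite[Expos\'es X and XII]{SGA2}, in the following form.

\begin{fact}\label{lefschetz}
Let $P$ be a normal projective variety of dimension at least $2$. Let $\Delta$ be an effective ample Cartier divisor contained in the smooth locus $P^\circ$. Then $\Delta$ is connected and $\pi_1(\Delta)\to\pi_1(P^\circ)$ is surjective. It is bijective if $\dim P\geq3$. Every open neighbourhood of $\Delta$ in $P^\circ$ has finite complement, and has the same fundamental group as $P^\circ$.
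\end{fact}

\begin{prop}\label{algebraize}
Let $\gX$ be a connected regular noetherian formal $k$-scheme of dimension $d\geq2$, whose reduced scheme is proper. Let $E$ be a Cartier divisor on $\gX$ whose ideal is an ideal of definition. Let $f:\gX\to\PP^n$ be unramified, with $f^*\cO(1)\cong\cL:=\cO(E)$. Then:
\begin{itemize}
\item[(i)] The ring $R=\bigoplus_mH^0(\gX,\cL^m)$ is finitely generated, and $P=\Proj R$ is a normal projective variety of dimension $d$.
\item[(ii)] The canonical section $\theta\in R_1$ defines an ample divisor $\Delta\subset P^\circ$, and $\gX$ is a finite \'etale cover of the completion of $P$ along $\Delta$.
\item[(iii)] If $d\geq3$, this cover is an isomorphism.
\end{itemize}
\end{prop}
\begin{proof}
As $\gX$ is connected and regular, $R$ is a normal domain. The scheme $E$ has pure dimension $d-1\ge1$ and is finite over $\PP^n$. So $H^0(E,\cL^m)=0$ for $m\ll0$. Elements of $R$ of very negative degree are therefore divisible by all powers of $\theta$, and vanish. Taking powers, we see that $R_m=0$ for all $m<0$.

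Now $R/\theta R$ embeds into $\bigoplus_{m\geq0}H^0(E,\cL^m)$. This is a finite module of dimension $d$ over the coordinate ring $k[x_0,\dots,x_n]$ of $\PP^n$. By induction on the degree, $R$ is finite over $k[x_0,\dots,x_n,\theta]$. Moreover $\dim R\leq d+1$.

The natural morphism $\gX\to P$ is unramified, because $f$ is. So it induces surjections of completed local rings. Their sources are domains of dimension at most $d$, since $P$ is normal. Hence they are isomorphisms. Thus $E\to\Delta$ is \'etale and proper, and it is surjective since $\Delta$ is connected. This proves (i) and (ii).

If $d\geq3$, the cover extends to a connected \'etale cover of $P^\circ$ by fact \ref{lefschetz}. Let $P'$ be the normalization of $P$ in it. Then $\gX$ maps to $P'$, so $\bigoplus_mH^0(P',\cO(m))\subset R$. This forces $P'=P$.
\end{proof}

\begin{prop}\label{pione}
Suppose that $r_i\ge1$ and that no $\sigma$-orbit of simple reflections of $H_i$ contains two adjacent nodes. Then the covering $D_i\to\Gamma_i\backslash D_i$ induces an isomorphism $\pi_1(\Gamma_i\backslash D_i)\cong\widehat\Gamma_i$.
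\end{prop}
\begin{proof}
By section \ref{special} and lemma \ref{DL}, the components of $D_i$ are simply connected. Their intersections are connected or empty. By descent, a finite \'etale cover of $D_i$ is therefore the same as a finite cover of the nerve. The nerve is the building, which is contractible. So all these covers are trivial, and the $\Gamma_i$-equivariant ones correspond to finite $\Gamma_i$-sets.
\end{proof}

\section{Proof of the Main Theorem}

We use the theorem of Zarhin and Mori \cite[Chapitre XII]{MB} in the following form.

\begin{fact}\label{tate}
Let $Y$ be an abelian scheme over a normal connected $k$-variety $S$. Then $\End^0(Y)\otimes\Q_\ell$ consists of those elements of $\End^0(Y_\xi)\otimes\Q_\ell$ which commute with $G_{\xi,\ell}$.
\end{fact}

Indeed, over a large finite field such elements commute with the Frobenius of $\xi$, and hence with the whole arithmetic fundamental group.

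In the first two sections of this chapter we assume that all $r_i\geq1$. It suffices to treat $\Gamma=\prod_i\Gamma_i$, since subgroups of finite index are reached by finite \'etale covers of $S$.

\subsection{Choice of Formal Family}
Choose $w$ by lemma \ref{choicew}. The weights of $\nu_w$ on each isoclinic part of $N(X)$ have sum zero. On the parts of slope $0$ and $1$ they must therefore vanish, so $H$ acts trivially there. Let $N$ be the sum of the other parts.

Let $U'\subset\prod_iH_i'(\Q_p)$ be the projection of $\prod_iU_i$. Choose $M\subset N^m$ by proposition \ref{lattice}, and form $\gZ=\prod_i\gZ_i$. The elements of $U'$ are automorphisms of the Dieudonn\'e module of every admissible point, so they act trivially on $\gZ$. Let $\xi$ be the point $h=1$, and put
$$\gX_i=\Gamma_i\backslash\gZ_i,\qquad\gX=\prod_i\gX_i.$$

Choose $U'$-stable lattices in the parts of $N(X)$ of slope $0$ and $1$. Add $m$ copies of the corresponding constant groups to the universal $p$-divisible group on $\gZ$, and call the result $\cH$. As in \cite[Chapter 6]{RZ}, there is a formal abelian scheme $\cY$ on $\gZ$ with $p$-divisible group $\cH$, and with a $p$-power quasi-isogeny to $X^m$ over each $\gZ^{(n)}$. It is $\Gamma$-equivariant, so it descends to $\gX$ together with its level $n_0$ structure. Over $\Gamma\backslash D$, its monodromy on $T^pX^m$ is the composition of the surjection $\pi_1(\Gamma\backslash D)\to\widehat\Gamma$ with $\rho$.

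Since $G(\R)$ is compact, $X^m$ has a $G$-invariant polarization. A multiple of it maps the chosen lattices into their duals. This multiple is a homomorphism at every admissible point, and so it polarizes $\cY$. Zarhin's trick gives a principal polarization on $(\cY\times\cY^t)^4$. We obtain a morphism
$$f:\gX\to\cA$$
to a Siegel moduli space of level $n_0$ over $k$. It is unramified by the Serre--Tate theorem.

Let $\cA^\circ\subset\cA$ be the Ekedahl--Oort stratum of the $p$-divisible group which occurs where $\tau_1\cdots\tau_c\neq0$. Then $f$ factors through the closure of $\cA^\circ$. That group is minimal, by lemma \ref{charts}(i) and proposition \ref{lattice}. By \cite{Oo} it is determined by its $p$-torsion, so the Newton polygon is constant on $\cA^\circ$.

By \cite[Theorem A]{Bo}, see also \cite{GK}, a positive power $\omega^a$ of the Hodge line bundle has a section on the closure of $\cA^\circ$ whose non-vanishing locus is exactly $\cA^\circ$. We may assume that $\omega^a$ defines an embedding $\cA\subset\PP^n$. By lemma \ref{charts}(i), the pull-back of this section to any $\Spec k[[t]]$ vanishes exactly on $\tau_1\cdots\tau_c=0$.

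The multiplicity is constant along the product of a component of $\Gamma_i\backslash D_i$ with $\prod_{j\neq i}\gX_j$, because this product is connected. So there are Cartier divisors $E_i$ on $\gX_i$, with support the whole of $\Gamma_i\backslash D_i$, such that
\begin{equation}\label{hasse}
f^*\omega^a\cong\cO(E_1)\boxtimes\dots\boxtimes\cO(E_c).
\end{equation}

\subsection{Choice of Base}\label{base}
Restrict $f$ to the slice $\gX_i$ through $\xi$. Proposition \ref{algebraize} gives a normal projective variety $P_i$ of dimension $r_i+1$, with an ample divisor $\Delta_i$. We keep the name $\xi$ for the images of that point.

By \eqref{hasse} and the K\"unneth formula, the coordinates of $f$ extend to sections over $\prod_iP_i$. They have no common zero on $\prod_i\Delta_i$. So $f$ extends to a morphism $\Omega\to\cA$, where $\Omega\subset\prod_iP_i^\circ$ is an open neighbourhood of $\prod_i\Delta_i$. This gives an abelian scheme on $\Omega$.

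For large $e$, let $S_i$ be a general member of the linear system $|e\Delta_i|$ through $\xi$, and put $S=\prod_iS_i$. The condition $S\subset\Omega$ is open, and it holds for the members $e\Delta_i$. So $S$ is a smooth connected projective subvariety of $\Omega$ of dimension $\sum_ir_i$.

We have $\pi_1(S)=\prod_i\pi_1(S_i)$. By fact \ref{lefschetz}, applied to the slices of $\Omega$ through $\xi$, the monodromy of the $i$th factor is computed by the diagram
\begin{equation}\label{diagram}
\pi_1(S_i)\twoheadrightarrow\pi_1(P_i^\circ)\leftarrow\pi_1(\Gamma_i\backslash D_i)\twoheadrightarrow\widehat\Gamma_i.
\end{equation}
The middle arrow has open image by proposition \ref{algebraize}(ii). So the monodromy image of $S$ contains the closure of $\rho(\Gamma)$ as an open subgroup.

The same is true for $\Omega$, since $\pi_1(S)\to\pi_1(\Omega)$ is surjective. Indeed, a connected finite \'etale cover of $\Omega$ stays connected over a general product of members of the $|e\Delta_i|$, by \cite[Th\'eor\`eme 6.3]{Jo}. It then stays connected over $S$, because the number of components is constant in a smooth proper family.

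After a finite \'etale cover of $\Omega$ and $S$, the image is exactly the closure of $\rho(\Gamma)$. By strong approximation, the closure of $\Gamma$ in $G(\A^{p,\infty})$ is open. So the monodromy group is $\rho(G)_{\Q_\ell}$ for every $\ell\neq p$.

Under the hypotheses of (iii) no cover is needed. All three arrows in \eqref{diagram} are then isomorphisms, by fact \ref{lefschetz} and propositions \ref{algebraize}(iii) and \ref{pione}. Hence $\pi_1(S)\cong\widehat\Gamma$.

It remains to reduce the dimension. Over $Z_\xi$, the summand $M_0\subset M$ defines an idempotent endomorphism of $(\cY\times\cY^t)^4$. At $\xi$ it commutes with $G$, and its image is equivariantly isogenous to $X$. By fact \ref{tate} it extends to a quasi-endomorphism over $\Omega$. This is integral over the completion at $\xi$, hence at the generic point, and hence over the normal variety $\Omega$. Its image, restricted to $S$, is the required $Y$. This proves (ii) and (iii), and it proves (i) if all $r_i\geq1$.

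\subsection{Anisotropic Factors}
We now prove (i) in general. Choose $w$ by lemma \ref{choicew}. If $r_i>0$, put $\tilde G_i=G_i$ and $\tilde H_i=H_i$.

If $r_i=0$, write $G_i=\Res_{F/\Q}\mathbf G$ with $\mathbf G$ absolutely simple. Then $H_i$ comes from the norm one group of a division algebra, of degree $n$ say, over a completion $F_{\mathfrak p}$. Choose a totally real extension $F'/F$ of degree $n$ in which $\mathfrak p$ is inert, and put $\tilde G_i=\Res_{F'/\Q}\mathbf G$. Its factor $\tilde H_i$ at $\mathfrak p$ has rank $n-1$. Over $K$, the inclusion $H_i\subset\tilde H_i$ is the diagonal of $H_i^n$. The image of $w_i$ has length $n$ and non-zero Newton cocharacter. So the image of $w$ is a Coxeter element of $\tilde H=\prod_i\tilde H_i$, and its axis meets the base alcove.

Over a large totally real Galois field $L$, the group $\tilde G=\prod_i\tilde G_i$ has a retraction onto $G_L$. The resulting map $\tilde G\to\Res_{L/\Q}G_L$ lets $\tilde G$ act on $X\otimes\cO_L$ with finite kernel. This extends the diagonal action of $G$, so the slope condition holds for the image of $w$.

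Apply the two previous sections to these data, using the same root curve in all $n$ copies. Then $\cY$ extends to an abelian scheme over $\Omega$, whose monodromy group is the image of $\tilde G$. Its fibre at $\xi$ is isogenous to a power $X^{m'}$. An element in the image of $\tilde G$ which commutes with $\Mat(m',\Q)$ acts in the same way through all conjugates of the retraction. So it lies in $\rho(G)$.

The lattice $M$ is also a Coxeter lattice for $(H,w)$. The corresponding germ $\Spf R$ at $\xi$ is obtained from that of $\tilde H$ by equating coordinates in \eqref{chart}. Over $R$ the display has Frobenius $\phi b([t])$ with $b(t)$ in $H$, so $\Mat(m',\Q)$ lifts to $\cY_R$.

Choose a large finitely generated normal subalgebra $R_0\subset R$, over which these endomorphisms and the map to $\Omega$ are defined. The monodromy group of $\cY_{R_0}$ lies in $\rho(G)_{\Q_\ell}$. Its Lie algebra $\mathfrak n$ does not change if $R_0$ is enlarged.

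By proposition \ref{versal}, an open subgroup of $G(\Q_p)$ preserves $\Spf R$. By Serre--Tate, each rational element of this subgroup lifts to a quasi-isogeny between $\cY_R$ and its pull-back under an automorphism of $R$. So it normalizes $\mathfrak n$. These elements are Zariski dense in $G$, and thus $\mathfrak n$ is an ideal.

By fact \ref{tate}, the complementary ideal is $(\Lie G\cap\End^0(\cY_{R_0}))\otimes\Q_\ell$. If it is not zero, then some $\Lie G_i$ lifts to $R$, and so does $\Lie H_i$. Choose an $H$-stable complement to $\Lie H_i$ in the endomorphism isocrystal. The components of the lifts in this complement vanish at $\xi$, so they vanish by rigidity. Therefore the isocrystal $(\Lie H_i,\sigma\circ\Ad b([t]))$ is spanned by its invariants at the generic point of $R$. This contradicts $\nu_{w_i}\neq0$.

So the monodromy group of $\cY_{R_0}$ is $\rho(G)_{\Q_\ell}$ for all $\ell$. Take a smooth alteration of $\Spec R_0$ and a point over $\xi$. By Bertini's theorem there is a smooth curve $S$ through this point with the same monodromy group for one $\ell$. The dimension of that group is independent of $\ell$ \cite{Ch}, so the same holds for all $\ell$. An idempotent of rank one in $\Mat(m',\Q)$ cuts out a factor of the generic fibre over $S$. Its N\'eron model is the required $Y$. \qed

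\begin{cor}\label{exceptional}
Let $G/\Q$ be of type $G_2$, $F_4$ or $E_8$ with $G(\R)$ compact. Let $B$ be its representation of dimension $7$, $26$ or $248$ respectively. Let $p$ be any prime, and let $U\subset G(\A^{p,\infty})$ be a sufficiently small compact open subgroup. Then there are a smooth projective $k$-variety $S$ of dimension $2$, $4$ or $8$, an isomorphism $\pi_1(S)\cong U$, and an abelian scheme over $S$ of relative dimension $\dim B$, on whose Tate module $U$ acts by two copies of $B\otimes\A^{p,\infty}$.
\end{cor}
\begin{proof}
Take $X=B\otimes\mathcal E$ with $\mathcal E$ a supersingular elliptic curve. The group $G_{\Q_p}$ is split. Let $\alpha$ be a simple root, with fundamental weight $\varpi$ and coweight $\varpi^\vee$. The corresponding maximal Levi subgroup has a basic element $b$ with Kottwitz invariant $\alpha^\vee$ \cite{Ko}. Its Newton cocharacter is $\varpi^\vee/\langle\varpi,\varpi^\vee\rangle$.

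In Bourbaki's numbering take $\alpha=\alpha_2$, $\alpha_2$ and $\alpha_4$ respectively. The largest weight of this cocharacter on the self-dual representation $B$ is $\frac12$, $\frac26$ and $\frac6{30}$. So $(G,X)$ is deformable, and theorem \ref{main}(iii) applies to $\Gamma=G(\Q)\cap U$.

The congruence kernel for the set $\{\infty,p\}$ is central, and the Margulis--Platonov conjecture holds for $G$ \cite[Chapter 9]{PlR}. So the congruence kernel is trivial by \cite[Theorems 2 and 3]{PR}. Hence $\widehat\Gamma=U$.
\end{proof}

\section{Proof of the Converse}

In this chapter we prove theorem \ref{converse}. We may pass to a finite cover and restrict to a suitable curve. So let $Y$ be defined over a smooth curve $S_0/\F_q$, with connected geometric and arithmetic monodromy groups. The latter is a reductive group $\mathbf A$, and the former is its derived group.

\subsection{Choice of Group}
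Fix embeddings of $\Q^{ac}$ into $\Q_\ell^{ac}$ and $\Q_p^{ac}$. Consider the Tannakian category generated by the $\ell$-adic sheaf of $Y$, and the one generated by the semisimplification of its overconvergent $F$-isocrystal. By the companion theorems of Lafforgue and Abe, the Frobenius traces identify their Grothendieck semirings with one and the same semiring of $\Q^{ac}$-valued functions. This semiring is stable under $\Gal(\Q^{ac}/\Q)$, and it determines the based root datum of $\mathbf A$. For these results see \cite{Ch,Dr,DA}.

So $\Gal(\Q^{ac}/\Q)$ acts on the based root datum, preserving the set $\Lambda$ of highest weights which occur in $Y$. By purity, complex conjugation sends an irreducible object to a Tate twist of its dual. Hence it acts on the Dynkin diagram by the opposition involution.

The category of $F$-isocrystals is defined over $\Q_p$, compatibly with this Galois action. The objects on which the centre of $\mathbf A$ acts trivially form a Tannakian category whose band has trivial centre. It is therefore neutral, say equivalent to the representations of an adjoint $\Q_p$-group $G_p^{ad}$.

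The geometric generic point of $S_0$ gives a class $\bar b\in B(G_p^{ad})$. Every value of the Kottwitz invariant is attained on $H^1(\Q_p,G_p^{ad})$ \cite{Ko}. After twisting the fibre functor, we may therefore assume that the invariant of $\bar b$ is zero. Then $\bar b$ comes from an element $b\in G_p(K)$ of the simply connected cover.

Inner forms can be prescribed at finitely many places \cite{BH}. So there is a simply connected $\Q$-group $G$ with the above Galois action on its Dynkin diagram, with $G_{\Q_p}=G_p$, and with $G(\R)$ compact.

Suppose that (N.2) fails for $G_i$. The object corresponding to $\Lie G_i$ has rational traces and weight zero. Its generic slopes vanish, and hence so do its slopes at all points. Its Frobenius eigenvalues are then units at all finite places and have absolute value $1$. So they are roots of unity of bounded degree. By Chebotarev's theorem the connected group $\mathbf A$ acts trivially on $\Lie G_i$, which is absurd.

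\subsection{Choice of Abelian Variety}
Let $\mu\in\Lambda$, with field of definition $L_\mu$, and let $n$ be the rank of the corresponding object. Its determinant is geometrically constant. So it is given by a Weil $q^n$-number $\pi_\mu\in L_\mu$ of weight one. This is an algebraic integer, being a product of Frobenius eigenvalues of $Y$. Put $e_\mu=v(\pi_\mu)/v(q^n)$. The generic slopes of the object are the numbers
\begin{equation}\label{slopes}
e_\mu+\langle\chi,\nu\rangle,
\end{equation}
where $\chi$ runs through its weights and $\nu$ is the Newton cocharacter of $b$. As slopes of $Y$, they lie in $[0,1]$.

By Honda--Tate theory there is an abelian variety $X_\mu/\F_{q^n}$ with an action of $L_\mu$, such that the $q^n$-Frobenius of its Dieudonn\'e module is $\pi_\mu$. Let $B_\mu$ be a representation of $G$ over $L_\mu$ which is geometrically a non-zero multiple of the irreducible one with highest weight $\mu$. Put
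$$X=\prod_\mu B_\mu\otimes_{L_\mu}X_\mu,$$
where $\mu$ runs through representatives of the Galois orbits in $\Lambda$.

The constituents of $V_\ell X$ are those with highest weight in $\Lambda$. In particular $\rho(G)$ is the derived group of $\mathbf A$ over $\Q_\ell^{ac}$. The slopes of $(N(X),\phi b)$ are the numbers \eqref{slopes} for all $\mu\in\Lambda$, so (N.1) holds. \qed

\appendix
\section{A lemma on Deligne--Lusztig varieties}

\begin{lem}\label{DL}
Let $\mathbf L$ be a connected reductive group over $\F_p$ in which every Frobenius orbit of simple reflections consists of commuting elements. Let $u$ be a product of simple reflections, one from each orbit. Then the closure $\overline X(u)$ of the Deligne--Lusztig variety in the flag variety is simply connected.
\end{lem}
\begin{proof}
The variety $\overline X(u)$ is smooth, projective and irreducible of dimension $\ell(u)$. Its boundary is the union of the analogous varieties for the Levi quotients of the proper rational parabolic subgroups. The nerve of the boundary is the Tits building of $\mathbf L(\F_p)$. We argue by induction on $\ell(u)$. For $\ell(u)\le1$ we have a point or a projective line.

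Let $\ell(u)\geq2$, and fix a rational Borel subgroup $\mathbf B$. The Borel subgroups which are not opposite to $\mathbf B$ form the support of an ample divisor in the flag variety. Let $\Theta$ be its intersection with $\overline X(u)$. The open Deligne--Lusztig variety does not meet $\Theta$ \cite[Corollary 2.5]{Lu}. So $\Theta$ is a union of boundary components. By fact \ref{lefschetz} it is connected, and $\pi_1(\Theta)\to\pi_1(\overline X(u))$ is surjective.

If $\ell(u)=2$, then $\Theta$ is a union of projective lines which meet in rational Borel subgroups not opposite to $\mathbf B$. The building is a generalized $m$-gon, so it has girth $2m$. The chambers at distance less than $m$ from a given one therefore form a tree. Hence $\Theta$ is a tree of projective lines, and $\pi_1(\Theta)=1$.

If $\ell(u)\geq3$, the Tits building is simply connected by the Solomon--Tits theorem. The boundary components are simply connected by induction. So the whole boundary is simply connected, and the surjection from $\pi_1(\Theta)$ factors through the trivial group.
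\end{proof}

\begin{thebibliography}{99}
\bibitem{BH} A. Borel, G. Harder, \emph{Existence of discrete cocompact subgroups of reductive groups over local fields}, J. reine angew. Math. 298 (1978).
\bibitem{Bo} G. Boxer, \emph{Torsion in the coherent cohomology of Shimura varieties and Galois representations}, thesis, Harvard 2015, arXiv:1507.05922.
\bibitem{BT} F. Bruhat, J. Tits, \emph{Groupes r\'eductifs sur un corps local II}, Publ. Math. IH\'ES 60 (1984).
\bibitem{B1} O. B\"ultel, \emph{Construction of abelian varieties with given monodromy}, Geom. Funct. Anal. 15 (2005), arXiv:1305.1024.
\bibitem{B2} O. B\"ultel, \emph{PEL moduli spaces without $\mathbb C$-valued points}, arXiv:0808.4091.
\bibitem{B3} O. B\"ultel, \emph{Further counterexamples to Zarhin's conjecture about microweights}, arXiv:2207.08706.
\bibitem{CS} A. Caraiani, P. Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. 186 (2017).
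\bibitem{Ch} C. Chin, \emph{Independence of $\ell$ of monodromy groups}, J. Amer. Math. Soc. 17 (2004).
\bibitem{DA} M. D'Addezio, \emph{The monodromy groups of lisse sheaves and overconvergent $F$-isocrystals}, Selecta Math. 26 (2020).
\bibitem{Dr} V. Drinfeld, \emph{On the pro-semisimple completion of the fundamental group of a smooth variety over a finite field}, Adv. Math. 327 (2018).
\bibitem{Fa} G. Faltings, \emph{Integral crystalline cohomology over very ramified valuation rings}, J. Amer. Math. Soc. 12 (1999).
\bibitem{GK} W. Goldring, J.-S. Koskivirta, \emph{Strata Hasse invariants, Hecke algebras and Galois representations}, Invent. Math. 217 (2019).
\bibitem{GH} U. G\"ortz, X. He, \emph{Basic loci of Coxeter type in Shimura varieties}, Cambridge J. Math. 3 (2015).
\bibitem{SGA2} A. Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux (SGA 2)}, North-Holland, 1968.
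\bibitem{Ha} R. Hartshorne, \emph{Cohomological dimension of algebraic varieties}, Ann. of Math. 88 (1968).
\bibitem{He1} X. He, \emph{Geometric and homological properties of affine Deligne--Lusztig varieties}, Ann. of Math. 179 (2014).
\bibitem{He2} X. He, \emph{Hecke algebras and $p$-adic groups}, Current Developments in Mathematics 2015.
\bibitem{HN} X. He, S. Nie, \emph{Minimal length elements of extended affine Weyl groups}, Compos. Math. 150 (2014); numbering as in arXiv:1112.0824.
\bibitem{Jo} J.-P. Jouanolou, \emph{Th\'eor\`emes de Bertini et applications}, Birkh\"auser, 1983.
\bibitem{Ka} N. Katz, \emph{Exponential sums and differential equations}, Ann. of Math. Studies 124, 1990.
\bibitem{Kim} W. Kim, \emph{Rapoport--Zink spaces of Hodge type}, Forum Math. Sigma 6 (2018).
\bibitem{Ko} R. Kottwitz, \emph{Isocrystals with additional structure}, Compos. Math. 56 (1985); part II, ibid. 109 (1997).
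\bibitem{Lau} E. Lau, \emph{Smoothness of the truncated display functor}, J. Amer. Math. Soc. 26 (2013).
\bibitem{Lu} G. Lusztig, \emph{Coxeter orbits and eigenspaces of Frobenius}, Invent. Math. 38 (1976).
\bibitem{MB} L. Moret-Bailly, \emph{Pinceaux de vari\'et\'es ab\'eliennes}, Ast\'erisque 129 (1985).
\bibitem{Oo} F. Oort, \emph{Minimal $p$-divisible groups}, Ann. of Math. 161 (2005).
\bibitem{Pi} R. Pink, \emph{$\ell$-adic algebraic monodromy groups, cocharacters, and the Mumford--Tate conjecture}, J. reine angew. Math. 495 (1998).
\bibitem{PlR} V. Platonov, A. Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.
\bibitem{PR} G. Prasad, A. Rapinchuk, \emph{Developments on the congruence subgroup problem after the work of Bass, Milnor and Serre}, arXiv:0809.1622.
\bibitem{RZ} M. Rapoport, T. Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Studies 141, 1996.
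\bibitem{Zh} X. Zhu, \emph{Affine Grassmannians and the geometric Satake in mixed characteristic}, Ann. of Math. 185 (2017).
\bibitem{Zi} T. Zink, \emph{The display of a formal $p$-divisible group}, Ast\'erisque 278 (2002).
\end{thebibliography}

\end{document}
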